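\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Crit}{Crit}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Poincar\'e functions and their derivatives]{On algebraic dependencies between Poincar\'e functions of algebraic arguments and their derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP_1,\dots,\cP_N$ be Poincar\'e functions of non-special rational functions, and $t_1,\dots,t_N$ non-constant rational functions on an irreducible algebraic variety $X$. We prove that the functions $\cP_j^{(m)}(t_j)$, $1\leq j\leq N$, $m\geq 0$, are algebraically independent over $\C(X)$, unless two of the arguments satisfy a monomial relation and the corresponding two Poincar\'e functions satisfy one of the relations classified by Pakovich. This is an Ax--Lindemann--Weierstrass theorem with derivatives for Poincar\'e functions. No assumptions on Julia sets or critical orbits are made.
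\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a rational function of degree at least two having a repelling fixed point $z_0$ with multiplier $\lambda$. By a {\it Poincar\'e function} of $A$ at $z_0$ we mean any solution, meromorphic on $\C$, of
$$\cP(\lambda z)=A(\cP(z)),\qquad \cP(0)=z_0,\qquad \cP'(0)\neq 0.$$
If $\cP(z)$ is one solution, the others are $\cP(cz)$, $c\in\C^*$. Latt\`es maps and conjugates of $z^{\pm n}$ and $\pm T_n$ are called {\it special}. Their Poincar\'e functions come from exponential and elliptic functions, and so satisfy differential equations and addition theorems.

This paper concerns the relations that remain in the non-special case. Given Poincar\'e functions $\cP_1,\dots,\cP_N$ of non-special $A_1,\dots,A_N$, and algebraic functions $t_1,\dots,t_N$ of one or several variables, we ask when the functions $\cP_j^{(m)}(t_j)$ are algebraically dependent.

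Two cases of this problem are known. For $N=1$, Ritt \cite{r26} proved that there are no relations (see also \cite{bb}, \cite{cas}, \cite{df}). For two functions with monomial arguments, without derivatives and over the constants, the answer is the main theorem of Pakovich \cite{pak}. It says that an irreducible relation
\begin{equation}\label{two}
f\big(\cP_1(z^{e_1}),\cP_2(z^{e_2})\big)=0,\qquad f\in\C[x,y],\quad \gcd(e_1,e_2)=1,
\end{equation}
defines a curve of genus zero. Moreover, a curve with a generically one-to-one rational parametrization $(X_1,X_2)$ occurs in \eqref{two}, for some Poincar\'e functions at $z_1,z_2$, exactly when
\begin{equation}\label{semi}
A_j^{\circ l_j}\circ X_j=X_j\circ B,\qquad X_j(z_0)=z_j,\qquad \ord_{z_0}X_j=ke_j,\qquad j=1,2,
\end{equation}
for some integers $l_1,l_2,k\geq 1$ and a rational function $B$ with a repelling fixed point $z_0$.

The parallel problem for B\"ottcher functions of polynomials has received more attention. Nguyen \cite{ng} treated several such functions with monomial arguments. Recently, Saleh \cite{sal} conjectured an Ax--Lindemann--Weierstrass theorem for the B\"ottcher function of one non-special polynomial, without derivatives, and proved it when the Julia set is disconnected. We know of no corresponding result for Poincar\'e functions.

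Let $t_1,\dots,t_N$ be non-constant elements of a field of meromorphic functions. We say that two distinct indices $i,j$ are {\it linked} if
$$t_i=c_is^{e_i},\qquad t_j=c_js^{e_j}$$
for an element $s$ of this field, constants $c_i,c_j\in\C^*$, and coprime positive integers $e_i,e_j$ such that $\cP_i(c_iz^{e_i})$ and $\cP_j(c_jz^{e_j})$ are algebraically dependent over $\C$. Thus, linked pairs are the relations \eqref{two}, and are described by \eqref{semi}. Our main result is that they account for all dependencies.

\begin{theorem}\label{main}
Let $\cP_1,\dots,\cP_N$ be Poincar\'e functions of non-special rational functions, $X$ an irreducible complex algebraic variety, and $t_1,\dots,t_N$ non-constant elements of $\C(X)$. Then the functions
\begin{equation}\label{all}
\cP_j^{(m)}(t_j),\qquad 1\leq j\leq N,\quad m\geq 0,
\end{equation}
are algebraically dependent over $\C(X)$ if and only if two of the indices are linked. Furthermore, being linked or equal is an equivalence relation, and if it has $r$ classes, then the functions \eqref{all} with $m\leq M$ generate a field of transcendence degree $r(M+1)$ over $\C(X)$.
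\end{theorem}

Theorem \ref{main} extends the theorem of \cite{pak} in four directions: it allows any number of functions, arbitrary algebraic arguments, derivatives, and non-constant coefficients. It has the same form as Pila's theorem \cite{pila} on the modular function. Here are two of its consequences.

\begin{corollary}\label{cor1}
Let $\cP_1,\dots,\cP_N$ be as above, and $X\subset\C^N$ an irreducible variety on which the coordinates $t_1,\dots,t_N$ are non-constant. Then the Zariski closure of the image of $X$ under $(\cP_1,\dots,\cP_N)$ is a product of curves, one for each class of linked indices. Its dimension equals $\dim X$ if and only if $X$ is also a product of curves indexed by these classes.
\end{corollary}

\begin{corollary}\label{cor2}
If $\cP$ is a Poincar\'e function of a non-special rational function, then the functions $\cP^{(m)}(z+b)$, $b\in\C$, $m\geq 0$, are algebraically independent over $\C(z)$. Thus, $\cP$ satisfies no algebraic differential-difference equation.
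\end{corollary}

We deduce Theorem \ref{main} from a statement in which neither the arguments nor the coefficients need be algebraic. For $\rho>0$, let $\cS_\rho$ be the differential field of germs of functions $h$, meromorphic in a punctured neighborhood of infinity, whose Nevanlinna characteristic satisfies $T(r,h)=o(r^\rho)$.

\begin{theorem}\label{germs}
Let $\cP_1,\dots,\cP_N$ be Poincar\'e functions of non-special rational functions of degrees $d_j$ at fixed points with multipliers $\lambda_j$. Let $t_j$ be germs of meromorphic functions with poles of orders $e_j\geq 1$ at infinity, and set $\rho_j=e_j\log d_j/\log|\lambda_j|$. If no two indices are linked, then the functions \eqref{all} are algebraically independent over $\cS_\rho$, where $\rho=\min_j\rho_j$.
\end{theorem}

In \cite{ng} and \cite{pak}, a relation is turned into an invariant variety by substitutions that iterate the functions involved. For general arguments these substitutions do not commute, and we count zeros instead. The domain is cut into small pieces, on each of which one of the functions $\cP_j(t_j)$ is an iterate of $A_j$ in a suitable coordinate. Typical pieces belonging to different functions turn out to be disjoint or almost identical. On each of them, a differential polynomial in the Schwarzian derivatives has nearly as many zeros as poles. So it has few zeros elsewhere, and can serve as a slowly varying coefficient for the next function. To separate the pieces we use the rigidity theorems of Levin \cite{lev} and of Ji and Xie \cite{jx} (see also \cite{dfg}). Passing to limits of subharmonic functions in value distribution is a method of Eremenko and Sodin \cite{es}.

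The plan of the paper is the following. In the second section, we construct a system of inverse branches and prove a dichotomy for measures of maximal entropy. In the third section, we study zeros and poles of differential polynomials on one piece. In the fourth section, we separate the pieces and prove the results stated above.

\section{Inverse branches and measures of maximal entropy}
\subsection{Known results}
Throughout, $A$ is a non-special rational function of degree $d\geq 2$. Its iterates are also non-special. We write $\D_r=\{|x|<r\}$. The letters $C,c$ denote positive constants that may change from line to line.

The measure of maximal entropy $\mu$ of $A$ is ergodic, has continuous local potentials, has the Julia set $J$ as its support, and satisfies $A^*\mu=d\mu$. Preimages of non-exceptional points equidistribute to $\mu$ (see \cite{lyu}). Let $\Crit f$ be the counting measure of the critical points of $f$, with multiplicities. Since $A$ has a non-exceptional critical point, there is $\kappa>0$ such that
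\begin{equation}\label{crit}
d^{-l}\Crit A^{\circ l}\to\kappa\mu\quad\text{outside the exceptional set.}
\end{equation}
By the Chern--Levine--Nirenberg inequality, a sequence of subharmonic functions that is bounded, or tends to zero, in $L^1_{\rm loc}$ has the same property in $L^1_{\rm loc}(\mu)$. We also use the following four results.

\begin{theorem}[Ritt \cite{r22}, \cite{r26}]\label{ritt}
A Poincar\'e function of $A$ is not periodic and satisfies no algebraic differential equation. \qed
\end{theorem}

\begin{theorem}[Levin \cite{lev}; see \cite{dfg}, Theorem 2.1]\label{levin}
For every disc $U\subset\C$ meeting $J$ there is $\eta_0>0$ such that the identity is the only univalent map $\tau$ on $U$ with $|\tau-\id|\leq\eta_0$ for which $\tau^*\mu$ is a positive multiple of $\mu$. \qed
\end{theorem}

\begin{theorem}[Ji and Xie \cite{jx}, Theorem 1.7]\label{jixie}
Let $A_1,A_2$ be non-special, with measures $\mu_1,\mu_2$. Let $\sigma$ be univalent on a disc meeting the Julia set of $A_1$, with $\sigma^*\mu_2$ a positive multiple of $\mu_1$. Then the graph of $\sigma$ lies in an irreducible algebraic curve that is preperiodic under $(A_1^{\circ l_1},A_2^{\circ l_2})$ for some $l_1,l_2\geq 1$. \qed
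\end{theorem}

\begin{theorem}[Przytycki, Urba\'nski, and Zdunik \cite{puz}; Zdunik \cite{zd}]\label{clt}
Let $\|\cdot\|$ denote the spherical norm. With respect to $\mu$, the variables
$$k^{-1/2}\Big(\log\|DA^{\circ k}\|-k\int\log\|DA\|\,d\mu\Big)$$
converge in law to a normal distribution of positive variance. \qed
\end{theorem}

\subsection{Cylinders}
If $\psi$ is a holomorphic inverse branch of $A^{\circ m}$, we call $|\psi|=m$ its {\it length}. Then $\mu(\psi(Y))=d^{-m}\mu(Y)$, and distinct branches of equal length on a common domain have disjoint images. The next lemma is a version of the constructions of nice sets and induced Markov maps due to Rivera-Letelier \cite{rl} and Dobbs \cite{dob}.

\begin{lemma}\label{cyl}
After a M\"obius conjugation of $A$, we have $0\in J$, the disc $\D_4$ contains no exceptional points, and there exist a domain $V$ with $\D_1\subset V\subset\D_{3/2}$ and a family $\cF\ni\id$ of inverse branches on $\D_4$ with the following properties.
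\begin{enumerate}
\item If $\psi\in\cF\setminus\{\id\}$, then $A\circ\psi\in\cF$, and
\begin{equation}\label{ret}
\psi(\D_2)\cap\D_2\neq\emptyset\ \Longrightarrow\ |\psi'|\leq 1/8\ \text{ on }\D_4.
\end{equation}
\item The sets $\psi(V)$, $\psi\in\cF$, are pairwise nested or disjoint, and cover $\mu$-almost all of $\CP$.
\item The set $\Sigma=\{g\in\cF: g(V)\subset V\}$ is a free monoid, and the branches $\phi\in\cF$ with $\phi(V)\subset\psi(V)$ are exactly the maps $\psi\circ g$, $g\in\Sigma$.
\item The generators $a$ of $\Sigma$ satisfy $\sum_a d^{-|a|}=1$ and $\sum_a|a|d^{-|a|}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place at $0$ a point of $J$ that is neither periodic nor postcritical. Let $U\ni 0$ be a disc without critical values of $A^{\circ 4}$, and $\mathcal G$ the set of all inverse branches on $U$. Recall that inverse branches on a disc meeting $J$ form a normal family, with constant limits as the length grows. Hence, after rescaling, $\D_4\subset U$ and \eqref{ret} holds for all $\psi\neq\id$ in $\mathcal G$.

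Let $\cF\supset\mathcal G$ consist of the branches $\psi$ on $\D_4$ such that all $A^{\circ i}\circ\psi$, $0\leq i<|\psi|$, satisfy \eqref{ret}. Then (1) holds. Moreover, if $\psi,\phi\in\cF$ and $\phi(\D_4)\subset\D_2$, then $\psi\circ\phi\in\cF$.

We claim that a connected finite union of sets $\psi(\D_1)$, $\psi\in\cF$, lies in $\phi(\D_{3/2})$, where $\phi$ is a shortest branch involved. Remove $\phi(\D_1)$ from the list of sets. By induction, every component of the remaining union lies in a set $\psi(\D_{3/2})$ that meets $\phi(\D_1)$, and necessarily $|\psi|>|\phi|$. Applying \eqref{ret} to $g=A^{\circ|\phi|}\circ\psi$, we get $g(\D_{3/2})\subset\D_{3/2}$ and $\psi=\phi\circ g$. This proves the claim.

Let $V$ be the component of $\bigcup_{\psi\in\cF}\psi(\D_1)$ containing $\D_1$. By the claim, $V\subset\D_{3/2}$. Each $\psi(V)$ is a connected subset of the same union, so it lies in $V$ as soon as it meets $V$. Therefore, if $\psi(V)$ meets $\phi(V)$ and $|\psi|\geq|\phi|$, then $g=A^{\circ|\phi|}\circ\psi$ belongs to $\Sigma$ and $\psi=\phi\circ g$. This gives the nesting. It also shows that the indecomposable elements $a$ of $\Sigma$ have disjoint images $a(V)$, whence (3) and the inequality $\sum_a d^{-|a|}\leq 1$.

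All but at most $2d-2$ branches of length $i$ in $\mathcal G$ have $d$ continuations of length $i+1$. Thus, for $m_1\geq 4$ there are at least $d^{m_1}/2$ branches of length $m_1$, and at most $4d^{1+m-m_1}$ of their continuations to length $m$ are lost. By equidistribution, at least
$$\big(\mu(\D_1)/2-4d^{1-m_1}-o(1)\big)d^m$$
branches of length $m$ in $\mathcal G$ send $0$ into $\D_1$, and so belong to $\Sigma$. Fixing a large $m_1$, we obtain
$$\frac{1}{1-\sum_a(y/d)^{|a|}}=\sum_{g\in\Sigma}(y/d)^{|g|}\geq\frac{c}{1-y},\qquad y\to 1^-,$$
which implies (4). By (4), almost every point of $V$ lies in infinitely many sets $\psi(V)$. The set of points with this property is forward invariant, so it has full measure by ergodicity.
\end{proof}

From now on, all rational functions are normalized as in Lemma \ref{cyl}. The sets $\psi(V)$, and the branches $\psi\in\cF$ themselves, are called {\it cylinders}, and the generators of $\Sigma$ are called {\it letters}. Every cylinder is uniquely a maximal cylinder composed with a word in the letters. The cylinders inside $\phi(V)$ containing a $\mu$-random point of $\phi(V)$ are $\phi\circ a_1\circ\dots\circ a_s$, where the $a_i$ are independent and take the value $a$ with probability $d^{-|a|}$. Since $\|DA\|$ is bounded, $\|D\psi\|\geq e^{-C|\psi|}$.

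Let $\cF_m$ be the set of cylinders that are maximal among those of length at least $m$. They partition $\CP$ up to measure zero. The probability of jumping from length $m-i$ to a length above $m+L$ is at most $\Pr(|a|>L+i)$. Summing over $i$ and using (4), we see that
\begin{equation}\label{over}
\sup_m\ \sum_{\psi\in\cF_m,\ |\psi|>m+L}\mu(\psi(V))\to 0\quad\text{as }L\to\infty.
\end{equation}
Notice also that, for fixed $s$, the cylinders of $\cF_m$ with fewer than $s$ letters have total measure tending to zero as $m\to\infty$.

\begin{lemma}\label{scale}
Let $\delta_n\not\equiv 0$ be holomorphic functions tending to zero locally uniformly on a bounded domain $U\subset\C$. For any $\eta,\eps>0$ there is $c>0$ such that, for large $n$, the domain $U$ is covered up to measure $\eps$ by disjoint cylinders $\phi$ with $\phi(\D_4)\subset U$ and
$$c\,|\phi'(0)|\leq|\delta_n\circ\phi|\leq\eta\,|\phi'(0)|\quad\text{on }\D_4.$$
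\end{lemma}

\begin{proof}
It suffices to work inside one cylinder $\phi_0$ with $\phi_0(\D_4)\Subset U$. Let $e^{-K}$ be the maximum of $|\delta_n\circ\phi_0|$ on $\overline{\D}_3$, so that $K\to\infty$. For a random point $x\in\phi_0(V)$, let $\phi_s=\phi_0\circ a_1\circ\dots\circ a_s$ be its cylinders, and set
$$r_s=|\phi_s'(0)|,\qquad \Delta_s=|\delta_n(\phi_s(0))|/r_s.$$
The Koebe and Cauchy estimates give $r_{s+i}\leq C8^{-i}r_s$ and
\begin{equation}\label{del}
\Delta_s=|\delta_n(x)|/r_s+O(e^{-K}),\qquad \Delta_{s+1}\leq e^{C|a_{s+1}|}(\Delta_s+e^{-K}).
\end{equation}
For $s\geq 1$, the first estimate holds with any point of $\phi_s(\D_4)$ in place of $x$. So it is enough to show that, with probability close to one, some $\Delta_s$ lies in $[2c,\eta/2]$.

The negative subharmonic functions $K^{-1}\log|\delta_n\circ\phi_0|$ have maximum $-1$ on $\overline\D_3$, so they are bounded in $L^1(V,\mu)$. Outside an event of arbitrarily small probability we therefore have $|\delta_n(x)|\geq e^{-C_1K}$, and then the first $s$ with $\Delta_{s+1}>\eta/2$ is at most $C_2K$. Suppose that $\Delta_s<2c$ for this $s$.

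If $\Delta_s<e^{-K/2}$, then $|a_{s+1}|\geq K/C$ by \eqref{del}. This has probability $O\big(K\Pr(|a|\geq K/C)\big)=o(1)$. Otherwise $e^{-i-1}<\Delta_s\leq e^{-i}$ for an integer $i$ with $|\log 2c|-1\leq i\leq K/2$, and $|a_{s+1}|\geq i/C$. For given $x$ and $i$, only boundedly many $\Delta_s$ lie in this interval, by \eqref{del}. Moreover, $\Delta_s$ is independent of $a_{s+1}$. Hence this case has probability at most $C\sum_{i\geq|\log 2c|-1}\Pr(|a|\geq i/C)$, which tends to zero with $c$.
\end{proof}

\begin{corollary}\label{zoom}
Assume in Lemma \ref{scale} that the maps $\sigma_n=\id+\delta_n$ are univalent and that $\eta$ is small enough. Then, for any choice of cylinders $\phi_n$ provided by the lemma, a subsequence of $\phi_n^{-1}\circ\sigma_n\circ\phi_n$ converges on $\D_3$ to a univalent map $\tau$ such that $\tau^*\mu$ is not a positive multiple of $\mu$ on $\D_1$.
\end{corollary}

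\begin{proof}
By the Koebe theorem, $c/C\leq|\phi_n^{-1}\circ\sigma_n\circ\phi_n-\id|\leq C\eta$ on $\D_3$, with an absolute constant $C$. Apply Theorem \ref{levin}.
\end{proof}

\subsection{A dichotomy for measures}
We need Theorem \ref{jixie} under the sole assumption that the measures are not mutually singular. As in \cite{lp} and \cite{jx}, we rescale at a typical point. A related statement about joinings was obtained by Bianchi and He \cite{bh}.

\begin{theorem}\label{dich}
Let $A_1,A_2$ be non-special, and $\sigma$ a univalent map on a domain $U$. If $\sigma^*\mu_2$ and $\mu_1$ are not mutually singular on $U$, then they are proportional on $U$, and the graph of $\sigma$ lies in an algebraic curve.
\end{theorem}

\begin{proof}
It suffices to prove proportionality near one point of the Julia set of $A_1$. Indeed, by Theorem \ref{jixie} the whole graph then lies in a preperiodic curve. On the desingularization of a periodic image of this curve, the pullbacks of $\mu_1$ and $\mu_2$ are both proportional to the measure of maximal entropy of the induced self-map. Pulling back gives proportionality on the original curve.

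We may thus assume that $U$ and $\sigma(U)$ are bounded in $\C$. By the Besicovitch differentiation theorem, there is a set $Y$ with $\mu_1(Y)>0$ on which the density $\theta$ of $\sigma^*\mu_2$ with respect to $\mu_1$ is bounded below by a positive constant and
\begin{equation}\label{bes}
|\sigma^*\mu_2-\theta(x)\mu_1|(x+\D_r)=o\big(\mu_1(x+\D_r)\big),\qquad r\to 0.
\end{equation}
Apply Lemma \ref{scale} with $\delta_n=1/n$ to both maps. For large $n$, the points $x$ of a subset of $Y$ of measure at least $\mu_1(Y)/2$ admit a cylinder $\phi_n$ of $A_1$ containing $x$ and a cylinder $\psi_n$ of $A_2$ containing $\sigma(x)$, with $|\phi_n'(0)|\asymp|\psi_n'(0)|\asymp 1/n$. Some $x\in Y$ has this property for infinitely many $n$.

Along a subsequence, $\phi_n^{-1}(x)$ converges to a point of the Julia set of $A_1$, and on a small disc $W$ about this point the maps $\sigma_n=\psi_n^{-1}\circ\sigma\circ\phi_n$ converge to a univalent map $\sigma_*$. We may assume that $\phi_n(W)\subset x+\D_{r_n}\subset\phi_n(\D_3)$ for some $r_n$. Then \eqref{bes} gives constants $c_n>0$ such that $c_n\sigma_n^*\mu_2\to\mu_1$ in total variation on $W$. Since $\sigma_n^*\mu_2\to\sigma_*^*\mu_2\neq 0$ weakly, $c_n$ tends to some $c_*>0$, and $c_*\sigma_*^*\mu_2=\mu_1$.

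On a smaller concentric disc, the maps $\tau_n=\sigma_*^{-1}\circ\sigma_n$ tend to the identity, and $\tau_n^*\mu_1\to\mu_1$ in total variation. Suppose that $\tau_n\neq\id$ for infinitely many $n$. Among the cylinders given by Lemma \ref{scale} for $\delta_n=\tau_n-\id$, we can choose $\phi$ with $|\tau_n^*\mu_1-\mu_1|(\phi(V))=o(\mu_1(\phi(V)))$. Any limit $\tau$ of $\phi^{-1}\circ\tau_n\circ\phi$ then satisfies $\tau^*\mu_1=\mu_1$ on $V$, contrary to Corollary \ref{zoom}. Hence $\sigma_n=\sigma_*$ for large $n$, and $\sigma^*\mu_2$ is proportional to $\mu_1$ on $\phi_n(W)$.
\end{proof}

\section{Differential polynomials in Schwarzian derivatives of iterates}
\subsection{Typical charts}
For a univalent $\xi:\D_4\to\C$, set $[\xi]=(\xi-\xi(0))/\xi'(0)$. By the Koebe theorem, if $g\in\Sigma$ has $s\geq 1$ letters, then
\begin{equation}\label{koebe}
[\xi\circ g]-[g]=O(8^{-s})
\end{equation}
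on compact sets, uniformly in $\xi$ and $g$. Thus, each sequence of letters $\omega=(a_1,a_2,\dots)$ defines a univalent {\it chart}
$$w_\omega=\lim_{s\to\infty}[a_s\circ\dots\circ a_1]$$
on $\D_4$, depending continuously on $\omega$. We give the space of sequences the product probability with weights $d^{-|a|}$. The following lemma is close in spirit to Casale's results on the Galois groupoid of a rational map \cite{cas}. Its proof uses a variant of the coherent families of Boshernitzan and Rubel \cite{br}.

\begin{lemma}\label{generic}
Consider a non-trivial algebraic differential equation with coefficients meromorphic on a disc in $\D_4$. The set $Z$ of those $\omega$ for which all functions $\alpha w_\omega+\beta$, $\alpha\neq 0$, satisfy this equation has probability zero.
\end{lemma}

\begin{proof}
Let $M$ bound the order and the degree of the equation. Call a family of holomorphic functions {\it coherent} if its members and all their affine images satisfy a common non-trivial equation of order and degree at most $M$ with meromorphic coefficients. This means that the maximal minors of the matrix of differential monomials vanish. Hence coherence can be tested on any subdomain and survives taking limits. It is also unaffected by a univalent change of the independent variable.

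Assume that $\Pr(Z)>0$. By the martingale convergence theorem, there are finite words whose continuations lie in $Z$ with conditional probability tending to one. For each such word, the charts of these continuations form a coherent family. Any finitely many charts are simultaneously approximated by members of these families, so the family of all charts is coherent.

Fix a letter $a$, and take as a new coordinate the translate $\zeta$ of $w_{(a,a,\dots)}$ in which $a(\zeta)=\zeta/\lambda$. Now $\Sigma$ acts on $U=\zeta(\D_4)$. Every $\zeta\circ g$ is an affine image of a chart, so $\Sigma$ is coherent. Order the monomials lexicographically, higher derivatives first. Let $H(y)=0$ be the monic equation for the affine images of $\Sigma$ with the least leading monomial. It is unique, also over any subdomain. For $g\in\Sigma$, the condition $H(y\circ g)=0$ is another such equation on $g(U)$ with the same leading monomial. Therefore, $y$ solves $H=0$ if and only if $y\circ g$ does.

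By minimality, there is an affine image $y_0$ of an element of $\Sigma$ at which the linearization of $H$ is non-zero. For $g\in\Sigma$, the function $y_0(g(t\zeta))$ solves $H=0$ for $t=\lambda^{-k}$, $k\geq 0$. By analyticity, it does so near $\zeta=0$ for all $|t|<2$. Hence $y_0(g(t\,g^{-1}(\zeta)))$ is a solution near $g(0)$. Differentiating at $t=1$, we find that the vector fields $X_g=g_*(\zeta\partial_\zeta)$, defined on the sets $g(U)$, satisfy a common linear differential equation with coefficients meromorphic on $U$.

Take the monic linear equation of least order $r$ with this property. It is invariant under $\Sigma$, since it is unique and $g^*X_{g\circ h}=X_h$. Distinct letters have no common fixed point, since otherwise they would commute. So every orbit of $\Sigma$ is infinite and relatively compact in $U$, and the coefficients of our equation have no poles. Its solutions therefore form an $r$-dimensional space of holomorphic vector fields on $U$, mapped onto itself by every $g^*$. Invariance under $a$ shows that this space is spanned by monomials. As $0$ is a regular point, these are $\zeta^i\partial_\zeta$, $0\leq i<r$, and $r\geq 2$ because $X_{\id}$ is a solution. Thus $1/g'$ and $g/g'$ are polynomials, and $g$ is rational. The same holds for $g^{-1}$, so $g$ is a M\"obius transformation.

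The inverse of the coordinate $\zeta$ extends to a Poincar\'e function $\cP$ of $A^{\circ|a|}$. Let $b\neq a$ be a letter, and $\gamma=\lambda^{|b|}b^{\circ|a|}$. Then $\cP\circ\gamma=\cP$ and $\gamma(0)\neq 0$. Since $\cP$ is transcendental, $\gamma$ fixes infinity, so $\gamma(\zeta)=\alpha\zeta+\beta$ with $\beta\neq 0$. By the functional equation, $\cP$ is also invariant under $\alpha\zeta+\lambda\beta$. Hence it has the period $(\lambda-1)\beta$, contrary to Theorem \ref{ritt}.
\end{proof}

\subsection{Limit potentials}\label{setting}
Let $S(f)$ be the Schwarzian derivative of $f$. Its poles are the critical points of $f$, and they are double. Write $f^\#=|f'|/(1+|f|^2)$. We regard the divisor $\dv h=\dv_0h-\dv_\infty h$ of a meromorphic function as a measure.

For the rest of this section we consider the following data depending on $n$: integers $l\to\infty$, univalent functions $\xi=[\xi]$ on $\D_4$, and holomorphic functions $\tau_j$ on $\D_3$, indexed by a fixed finite set $I$. We assume that, uniformly on $\D_3$,
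\begin{equation}\label{nodes}
\tau_j-\xi=O(e^{-Cl})\ \text{ for every }C,\qquad \log|\tau_i-\tau_j|=o(d^l)\ \text{ for }i\neq j.
\end{equation}
Set $Q=A^{\circ l}\circ\xi^{-1}$ and $\sigma_j=\xi^{-1}\circ\tau_j$. We suppress $n$ and take limits along a free ultrafilter, which replaces repeated passage to subsequences.

If $h$ is a sequence of holomorphic functions on $\D_2$ with $d^{-l}\log|h|$ locally bounded above, then
$$u_h=\lim d^{-l}\log|h|$$
exists in $L^1_{\rm loc}$ and is subharmonic, or else is identically $-\infty$ (see \cite{hor}, Section 3.2, for this and for the Hartogs lemma). We extend the notation to quotients $h_1/h_2$ with $u_{h_2}\not\equiv-\infty$. Almost everywhere,
\begin{equation}\label{rules}
u_{h_1h_2}=u_{h_1}+u_{h_2},\qquad u_{h_1+h_2}\leq\max(u_{h_1},u_{h_2}),\qquad u_{h'}\leq u_h.
\end{equation}
The last inequality follows for holomorphic $h$ from the Hartogs lemma and the Cauchy estimate, and then for quotients from the Leibniz rule.

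Let $\cO$ be the differential ring of holomorphic sequences $v$ with $u_v\leq 0$. By the maximum principle, either $u_v\equiv 0$ or $u_v<0$ everywhere. The sequences of the second kind form a prime differential ideal $\fm$. By \eqref{nodes}, the differences $\tau_i-\tau_j$ and the derivatives $\tau_j'$ are units of $\cO$. For a polynomial $D$ over $\cO$ in variables $Y_{j,m}$, $j\in I$, $m\geq 0$, let $h_D$ be its value at
$$Y_{j,m}=S(Q)^{(m)}\circ\tau_j,$$
and write $u_D$ for $u_{h_D}$.

\begin{lemma}\label{usc}
The function $u_D$ is non-positive. It is identically $-\infty$ or is the sum of a subharmonic and a continuous function. If $u_D(x_0)<0$, then on a neighborhood of $x_0$
\begin{equation}\label{tiny}
|h_D|\prod_{j\in I}\big((A^{\circ l})^\#\circ\sigma_j\big)^C\leq\exp(-c\,d^l)
\end{equation}
for some $C,c>0$.
\end{lemma}

\begin{proof}
Write $A^{\circ l}=p/q$ using the iterates of a homogeneous lift of $A$. Then $d^{-l}\log(|p|^2+|q|^2)$ converges uniformly on $\D_4$ to a continuous function $G$. Set $r=p'q-pq'$, so that $|r|=(A^{\circ l})^\#(|p|^2+|q|^2)$. We have $u_r\leq G$, and evaluation at a repelling periodic point shows that $u_r\not\equiv-\infty$. By \eqref{crit}, $u_r$ is a potential of $\kappa\mu$, so it is continuous.

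The function $S(Q)^{(m)}\circ\tau_j$ is a differential polynomial, with bounded coefficients, in the logarithmic derivatives of $r\circ\sigma_j$ and $q\circ\sigma_j$. If $u_q\equiv-\infty$, we use $p$ instead of $q$. Thus $u_D\leq 0$ by \eqref{rules}. For a large integer $C$, the function $h_D\prod_j(r\circ\sigma_j)^C$ is holomorphic, and its limit potential is $u_D+C|I|u_r$. This proves the second assertion. The third follows from the Hartogs lemma and the inequality $u_r\leq G$.
\end{proof}

\subsection{Balance between zeros and poles}
We begin with constant coefficients. For $D\in\C[Y_0,\dots,Y_M]$, denote by $D[l,\omega]$ the value of $D$ at $Y_m=S(A^{\circ l}\circ w_\omega^{-1})^{(m)}\circ w_\omega$.

\begin{lemma}\label{const}
There is an infinite set $\Lambda\subset\mathbb N$ such that the following holds for almost every $\omega$. Given $i,M\geq 0$, $\eps>0$, and $\chi\in C_c^\infty(V)$, for all large $l\in\Lambda+i$ and all non-zero $D\in\C[Y_0,\dots,Y_M]$ of degree at most $M$ we have
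\begin{equation}\label{bal}
D[l,\omega]\not\equiv 0,\qquad |\langle\dv D[l,\omega],\chi\rangle|<\eps d^l.
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a small disc about a Fatou point whose orbit avoids the critical points. We use the classification of Fatou components (see \cite{mil}). If $W$ is not in a superattracting basin, the linearizing or Fatou coordinate shows that all $A^{\circ l}$ are univalent on $W$. Then $S(A^{\circ l})$ is locally bounded, and we set $c_l=1$. In a superattracting basin, $A^{\circ l}=B\circ\phi^{N_l}$ on $W$ for large $l$. Here $B$ is one of finitely many univalent germs at zero, $0<|\phi|<1$, $\phi'\neq 0$, and $N_l\to\infty$. We set $c_l=N_l^2$, so that $S(A^{\circ l})/c_l\to-\frac12(\phi'/\phi)^2$.

Fix countably many such discs, so that every non-empty open subset of the Fatou set in $\D_2$ contains one. Choose $\Lambda$ by the diagonal process so that, on each of them and along each $\Lambda+i$, we have $S(A^{\circ l})/c_l\to f$ and $1/c_l\to\theta\in\{0,1\}$. The pair $(f,\theta)$ is non-zero. For $w=w_\omega$, the chain rule gives
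$$c_l^{-1}S(A^{\circ l}\circ w^{-1})\circ w\to\Psi=(f-\theta S(w))/w'^2.$$

For almost every $\omega$, none of these countably many $\Psi$, regarded as a function of $w$, satisfies an algebraic differential equation over $\C$. Indeed, such an equation forces the Wronskian of all differential monomials in $\Psi$ of some bounded order and degree to vanish. This is a differential equation for $w(x)$, shared by the affine images of $w$. It is non-trivial, because $\Psi$ can be prescribed to be any non-vanishing germ in $w$ by solving $f(x)(dx/dw)^2+\theta S(x)=\Psi$ for $x=x(w)$. So Lemma \ref{generic} applies.

Fix such an $\omega$. Take any sequence $l\to\infty$ in $\Lambda+i$ and any sequence of polynomials $D$ whose largest coefficient is $1$. We are in the setting of Section \ref{setting} with $|I|=1$ and $\tau=\xi=w_\omega$, and it suffices to prove that $u_D\equiv 0$. Otherwise, the open set $O=\{u_D<0\}$ is non-empty.

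Suppose that $O$ contains one of the discs $W$. Divide $D(c_lY)$ by its largest coefficient, which has modulus at least $1$. The limit is a non-zero polynomial, and it does not vanish identically on $\Psi$. Hence $u_D\geq 0$ on $W$, a contradiction.

Thus $O$ meets $J$ and contains a repelling periodic point $x_0$, say of period $k$ and multiplier $\lambda$. Write $l=sk+k'$ with $0\leq k'<k$. The functions $Q(w_\omega(x_0)+\lambda^{-s}\zeta)$ converge to $A^{\circ k'}\circ\cP(\zeta)$, where $\cP$ is a Poincar\'e function of $A^{\circ k}$. Passing to the variable $\zeta$ multiplies the coefficients of $D$ by non-negative powers of $\lambda$. Normalizing them as before and using \eqref{tiny}, we obtain in the limit a non-trivial algebraic differential equation for $S(A^{\circ k'}\circ\cP)$. This contradicts Theorem \ref{ritt}.
\end{proof}

To add up local counts, we use the following identity. Let $\varphi\geq 0$ be a test function, and let $\chi_B$ be finitely many continuous functions with values in $[0,1]$ and disjoint compact supports. Let $\varphi_B$ be the minimum of $\varphi$ on the support of $\chi_B$. Then $\widetilde\varphi=\varphi-\sum_B\varphi_B\chi_B$ is non-negative, and
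\begin{equation}\label{glue}
\langle\dv h,\varphi\rangle=\sum_B\varphi_B\langle\dv h,\chi_B\rangle+\langle\dv_0h,\widetilde\varphi\rangle-\langle\dv_\infty h,\widetilde\varphi\rangle.
\end{equation}

\begin{proposition}\label{local}
In the setting of Section \ref{setting}, if some coefficient of $D$ is not in $\fm$, then $u_D\equiv 0$. In particular, $h_D\not\equiv 0$ and $\langle\dv h_D,\chi\rangle=o(d^l)$ for every $\chi\in C_c^\infty(\D_2)$.
\end{proposition}

\begin{proof}
{\it Step 1: reduction to weighted homogeneous polynomials.} Suppose that $u_D<0$ on a disc $O$. Let $\mathcal K$ be the fraction field of $\cO/\fm$, and extend its derivation by $Y_{j,m}'=\tau_j'Y_{j,m+1}$. By \eqref{rules} and Lemma \ref{usc}, the polynomials whose limit potential is negative almost everywhere on $O$ define a radical differential ideal $\mathfrak p$ of $\mathcal K[Y]$. It contains the square-free part $D_0$ of $D$, and its derivative $D_0'$. These are coprime. Indeed, an irreducible polynomial $D_1$ does not divide $D_1'$: if $Y_{j,m}$ occurs in $D_1$ with $m$ maximal, the coefficient of $Y_{j,m+1}$ in $D_1'$ is $\tau_j'\,\partial D_1/\partial Y_{j,m}$.

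Let $D_0,D_0'$ involve only $Y_{j,m}$ with $m<k$. List the nodes $\tau_j$, each repeated $k$ times, and let $Z_m$ be the divided difference of $S(Q)$ at the first $m+1$ nodes. The variables $Z_m$, $m<k|I|$, are related to the $Y_{j,m}$, $m<k$, by a linear substitution invertible over $\cO$. Let the multiplicative group act by $Z_m\mapsto t^{m+2}Z_m$. The set $D_0=D_0'=0$ has codimension at least two, so its orbit is not Zariski dense. By the Nullstellensatz, $\mathfrak p$ contains a non-zero polynomial that is homogeneous for the weights $m+2$.

It is therefore enough to prove the proposition for
$$D=\sum_\alpha v_\alpha Z^\alpha,\qquad v_\alpha\in\cO\setminus\fm,$$
where all monomials have the same weight $p$. Set $h=h_D$. Since $d^{-l}\log(|v_\alpha|^2+|v_\beta|^2)\to 0$ in $L^1_{\rm loc}$, every ratio $v_\alpha/v_\beta$ has spherical area $o(d^l)$ on compact sets.

{\it Step 2: choice of cylinders.} Fix a test function $\varphi\geq 0$ supported in $\D_r$, $1<r<2$, and a small $\eps>0$. Choose $\chi\in C_c^\infty(V)$ with
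\begin{equation}\label{chi}
0\leq\chi\leq 1,\qquad \int\chi\,d\mu>(1-\eps)\mu(V),
\end{equation}
and choose $L$ making the supremum in \eqref{over} less than $\eps$. Let $M$ bound the degree of $D$ and the number of its variables. By Lemma \ref{const}, for large $l_0\in\Lambda$ there is a compact set $K$ of probability at least $1-\eps/(L+1)$ such that \eqref{bal} holds for all $\omega\in K$ and all exponents $l'\in[l_0,l_0+L]$. By \eqref{crit}, we may also assume that
\begin{equation}\label{many}
\langle\Crit A^{\circ l'},\chi\rangle>(1-\eps)\kappa\,d^{l'}\mu(V)
\end{equation}
for these $l'$. Fix $l_0$ and $K$.

Consider the cylinders $\psi\in\cF_{l-l_0-L}$ that meet $\D_r$. We discard three families of them. First, we discard those for which $l'=l-|\psi|$ is less than $l_0$, losing measure at most $\eps$. Next, let $s\to\infty$ slowly. We discard the cylinders that do not end in $a_s\circ\dots\circ a_1$ for an initial segment $(a_1,\dots,a_s)$ of an element of $K$. Cylinders of a given length ending in a given word $g$ have total measure at most $d^{-|g|}$, so this loses at most $\eps+o(1)$. Finally, the sets $\psi(\D_3)$ overlap at most $L+1$ times, and each cylinder has measure comparable to $d^{-l}$. So, at the cost of measure $o(1)$, we may assume that all $v_\alpha/v_\beta$ have spherical area $o(1)$ on each $\psi(\D_3)$.

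{\it Step 3: the limit on a cylinder.} Take any sequence of remaining cylinders. Then $l'$ may be taken constant, and $[\xi\circ\psi]\to w_\omega$ with $\omega\in K$, by \eqref{koebe}. The ratios $(v_\alpha/v_\beta)\circ\psi$ have constant limits on $\D_3$, and for a suitable $\beta$ all these limits are finite. Set $t=(\xi\circ\psi)'(0)$. Since $|t|\geq e^{-Cl}$, condition \eqref{nodes} gives $\psi^{-1}\circ\sigma_j\circ\psi\to\id$. Hence, away from the critical points of $A^{\circ l'}$,
$$t^{m+2}Z_m\circ\psi\to\frac{1}{m!}\,S(A^{\circ l'}\circ w_\omega^{-1})^{(m)}\circ w_\omega.$$
By homogeneity, there is a non-zero polynomial $D_*$ over $\C$ such that
\begin{equation}\label{lim}
t^p\,(h/v_\beta)\circ\psi\to D_*[l',\omega]\not\equiv 0
\end{equation}
away from these points. The left side has a bounded number of poles on compact sets, so its divisors converge by the argument principle. Let $\chi_\psi=\chi\circ\psi^{-1}$. As $v_\beta$ is holomorphic, \eqref{bal} and \eqref{many} show that, for all remaining cylinders,
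$$\langle\dv h,\chi_\psi\rangle\geq-\eps d^{l'},\qquad \langle\Crit(A^{\circ l}\circ\sigma_j),\chi_\psi\rangle\geq(1-\eps)\kappa\,d^l\mu(\psi(V)).$$

{\it Step 4: conclusion.} Fix $\alpha$. Since $d^{-l}\log|v_\alpha|\to 0$ in $L^1_{\rm loc}(\mu)$, we can choose the cylinder in Step 3 so that $|v_\alpha|\geq\exp(-o(d^l))$ at one of its points. Take a circle $|y|=r'$, $2<r'<3$, that avoids the zeros of $D_*[l',\omega]$ and the critical points of $A^{\circ l'}$. By the maximum principle, the same bound for $v_\alpha$ holds at some $\psi(y)$ with $y$ on this circle. At this point $|h|\geq\exp(-o(d^l))$ by \eqref{lim}, and $(A^{\circ l})^\#\circ\sigma_j\geq c$. By Lemma \ref{usc}, $u_D$ vanishes at the limit of these points.

The pole divisor of $h$ is at most $C\sum_j\Crit(A^{\circ l}\circ\sigma_j)$. By \eqref{crit} and Step 3, we have $\langle\dv_\infty h,\widetilde\varphi\rangle\leq C\eps d^l$ in \eqref{glue}, with $C$ independent of $\eps$. Since $\sum_\psi d^{l'}\leq d^l/\mu(V)$, we get $\langle\dv h,\varphi\rangle\geq-C\eps d^l$. Thus $u_D$ is subharmonic on $\D_2$. It is non-positive and vanishes at a point, so $u_D\equiv 0$.
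\end{proof}

\section{Algebraic dependencies between Poincar\'e functions and their derivatives}
\subsection{Separation of pieces}
Write the germs of Theorem \ref{germs} as $t_j=c_js_j^{e_j}$, where $s_j(z)=z+O(1)$, and set $x_j(w)=\cP_j(c_jw^{e_j})$. Until Section \ref{proofs}, we assume that all $\rho_j$ equal $\rho$ and that the indices are divided into {\it groups} as follows. Within a group, $A_j,\cP_j,c_j,e_j$ are the same, and the germs $s_j$ are distinct. For $i,j$ in different groups, $x_i$ and $x_j$ are algebraically independent over $\C$. By Theorem \ref{dich}, the measures $\nu_j=x_j^*\mu_j$ of different groups are mutually singular.

By recurrence in the compact group $\prod_j\C^*/\lambda_j^{\mathbb Z}$, there are real numbers $R=R_n\to\infty$ and integers $k_j$ such that $R^{e_j}\lambda_j^{-k_j}\to 1$. Then $d_j^{k_j}\sim R^\rho$. We work in the coordinate $w=z/R$. Set
$$\widehat s_j(w)=s_j(Rw)/R,\qquad \widehat x_j(w)=\cP_j\big(\lambda_j^{-k_j}c_j(Rw)^{e_j}\big).$$
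Then $\widehat s_j\to\id$ and $\widehat x_j\to x_j$ on $\C^*$, and $\cP_j(t_j(Rw))=A_j^{\circ k_j}\circ\widehat x_j\circ\widehat s_j(w)$. A Poincar\'e function omits the exceptional points, so \eqref{crit} gives
\begin{equation}\label{crit2}
R^{-\rho}\Crit\cP_j(t_j(Rw))\to\kappa_j\nu_j\quad\text{on }\C^*.
\end{equation}
Let $\Omega$ be $\C^*$ with the critical points and poles of all $x_j$ removed. All statements about pieces below refer to an arbitrary fixed compact subset of $\Omega$.

Choose integers $m_j$, equal within a group, with $d_j^{k_j-m_j}\asymp\log^2R$. Let $\psi\in\cF_{m_j}$ be a cylinder of $A_j$, and $\beta:\D_4\to\C^*$ a holomorphic map with $\widehat x_j\circ\beta=\psi$. Set $b=\widehat s_j^{\,-1}\circ\beta$. We call $B=b(\D_3)$ a {\it $j$-piece} of {\it level} $l=k_j-|\psi|$ and {\it weight} $d_j^l$. Notice that
$$\cP_j(t_j(R\,b(x)))=A_j^{\circ l}(x).$$
Pieces of one group coming from the same $\beta$ are called {\it twins}. The diameters of the pieces tend to zero. For fixed $j$, the sets $\beta(V)$ are disjoint, have $\widehat x_j^{\,*}\mu_j$-measure $d_j^{l-k_j}\mu_j(V)$, and cover compact sets up to measure $o(1)$. A family of pieces is {\it negligible} if its total weight is $o(R^\rho)$.

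For distinct $i,j$ in one group, $|\widehat s_i-\widehat s_j|\asymp R^{-\gamma_{ij}}$ with an integer $\gamma_{ij}\geq 1$. We say that $i$ and $j$ are {\it close} at $\beta$, and at the corresponding pieces, if $i=j$ or
$$R^{-\gamma_{ij}}\leq|\beta'(0)|\exp(-\log^{1/4}R).$$
This is an equivalence relation, because $\gamma_{ij}\geq\min(\gamma_{ip},\gamma_{pj})$. Indices from different groups are never close.

\begin{lemma}\label{sep}
One can remove a negligible family of pieces, closed under passing to twins, so that the remaining pieces have weight at least $\log^{3/2}R$ and satisfy the following condition. If an $i$-piece meets a $j$-piece, then $i$ and $j$ are close at both of them.
\end{lemma}

\begin{proof}
By \eqref{over} and a diagonal argument, it suffices to consider pieces with $|\psi|\leq m_j+L$ for a fixed $L$. Their weights are comparable to $\log^2R$. On the cylinder $\psi(V)$ we have
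$$\log|\beta'(0)|=-\log\|DA_j^{\circ|\psi|}\|+O(1),\qquad |\psi|\asymp\log R.$$
By Theorem \ref{clt}, the pieces with $\big|\log(R^{\gamma_{ij}}|\beta'(0)|)\big|\leq\log^{1/4}R$ form a negligible family. We remove them. Now $|\beta'(0)|=o(R^{-\gamma_{ij}})$ whenever $i,j$ are in one group and not close at $\beta$.

Fix $i\neq j$. Call an $i$-piece $B$ and a $j$-piece $\widetilde B$ a {\it bad pair} if they meet and $i,j$ are not close at $B$. Take a maximal family of bad pairs in which no piece occurs twice. Removing its pieces and their twins destroys all bad pairs. So we must show that this family has $o(R^\rho/\log^2R)$ members. Assume that this fails along a subsequence.

Suppose that $i,j$ are in different groups. Multiply the counting measures of the centers of the pieces $B$, and of the pieces $\widetilde B$, by $R^{-\rho}\log^2R$. They have a common non-zero limit, which is bounded by both $C\nu_i$ and $C\nu_j$. This is impossible.

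Suppose that $i,j$ are in one group, and drop the indices from the common data. We may restrict to a small disc on which $x_i$ is univalent. The map $\sigma=\widehat x\circ\widehat s_j\circ\widehat s_i^{\,-1}\circ\widehat x^{-1}$ satisfies $|\sigma-\id|\asymp R^{-\gamma_{ij}}$. Our pairs give cylinders $\psi,\widetilde\psi$ such that $\sigma(\psi(\D_3))$ meets $\widetilde\psi(\D_3)$ and $|\psi'(0)|=o(R^{-\gamma_{ij}})$. The total measure of the cylinders $\psi$ is bounded below.

Apply Lemma \ref{scale} to $\sigma-\id$, with small $\eps$ and $\eta$. It gives cylinders $\phi$ with $|\phi'(0)|\asymp R^{-\gamma_{ij}}$, so none of them lies inside a cylinder $\psi$. Hence, in one of them, the cylinders $\psi=\phi\circ g$ have relative measure at least $c$. There are thus at least $c\,d^{m-|\phi|}$ such words $g$. Since $g'(0)\to 0$, we have $m-|\phi|\to\infty$.

For the partner $\widetilde\psi$ of $\phi\circ g$, set $\widetilde g=A^{\circ|\phi|}\circ\widetilde\psi\in\cF$. The set $\widetilde g(\D_3)$ has diameter $o(1)$ and meets $\phi^{-1}\circ\sigma\circ\phi\,(g(\D_3))$. In particular, $\widetilde\psi=\phi\circ\widetilde g$ on $\D_3$, and the sets $\widetilde g(V)$ are disjoint. Let $\tau$ be a limit of $\phi^{-1}\circ\sigma\circ\phi$. The counting measures of the points $g(0)$ and $\widetilde g(0)$, multiplied by $d^{|\phi|-m}$, have limits $\theta\neq 0$ and $\tau_*\theta$, both bounded by $C\mu$. So $\tau^*\mu$ and $\mu$ are not mutually singular on $\D_3$. By Theorem \ref{dich} they are proportional, contrary to Corollary \ref{zoom}.
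\end{proof}

From now on, we use only the pieces that remain after Lemma \ref{sep}.

\subsection{Counting zeros}
The functional equation gives the classical estimate $T(r,\cP_j\circ t_j)=O(r^{\rho_j})$. Nevanlinna theory applies in a punctured neighborhood of infinity with additional errors $O(\log r)$. Hence, by the lemma on the logarithmic derivative, any polynomial $h$ over $\cS_\rho$ in the functions
$$f_{j,m}=S(\cP_j)^{(m)}\circ t_j$$
satisfies
\begin{equation}\label{nev}
T(r,h)=O(r^\rho),\qquad m(r,h)=o(r^\rho).
\end{equation}

\begin{proposition}\label{count}
Let $E\subset\{1,\dots,N\}$, and let $h$ be the value of a non-zero polynomial over $\cS_\rho$ at the functions $f_{j,m}$, $j\in E$, $m\geq 0$. Then $h\not\equiv 0$. Moreover, in any compact subset of $\Omega$, the function $h(Rw)$ has only $o(R^\rho)$ zeros and poles outside the $j$-pieces with $j\in E$.
\end{proposition}

\begin{proof}
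We use induction on $|E|$. For $E=\emptyset$ the statement follows from the first main theorem. Let $E\neq\emptyset$. We regard all functions as functions of $w$.

For an $i$-piece $B$ with $i\in E$, let $I(B)$ be the set of $j\in E$ close to $i$ at $B$. Call $B$ {\it principal} if $i=\min I(B)$. By Lemma \ref{sep}, the sets $b(V)$ of principal pieces are disjoint, and $B$ meets no $j$-piece with $j\in E\setminus I(B)$. Fix $\eps>0$, choose $\chi$ as in \eqref{chi} for each group, and set $\chi_B=\chi\circ b^{-1}$.

{\it Step 1: one piece.} We show that, after discarding a negligible family, the principal pieces satisfy uniformly
\begin{equation}\label{piece}
h\circ b\not\equiv 0,\qquad \langle\dv h,\chi_B\rangle=o(d^l),
\end{equation}
where $d^l$ is the weight of $B$. Fix $I=I(B)$, and write $h$ as a polynomial in the $f_{j,m}$, $j\in I$. Its non-zero coefficients $v_\alpha$ involve only indices from $E\setminus I$. Apply the induction hypothesis to the $v_\alpha$ and to their non-zero differences. Pieces with the same index and level are disjoint. So, by \eqref{over}, outside a negligible family each of these functions has $o(d^l)$ zeros and poles in $B$.

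Take any sequence of the remaining principal pieces. By the Ahlfors--Dufresnoy inequality (\cite{tsu}, Chapter VI), a meromorphic function that takes the values $0,1,\infty$ at most $k$ times in $\D_3$ has spherical area at most $C(k+1)$ on $\D_2$. Thus all $(v_\alpha/v_{\alpha'})\circ b$ have spherical area $o(d^l)$ on $\D_2$. Choose a coefficient $v_0$ such that $|v_0\circ b|$ is the largest of the $|v_\alpha\circ b|$ on a subset of $\D_1$ of area at least $c$. By the Riesz decomposition, we can write
$$(v_\alpha/v_0)\circ b=p_\alpha/q_\alpha$$
with holomorphic $p_\alpha,q_\alpha$ such that $\log(|p_\alpha|^2+|q_\alpha|^2)$ is the non-positive Green potential in $\D_2$ of a measure of mass $o(d^l)$. Then $p_\alpha,q_\alpha\in\cO$, and they are not both in $\fm$. By the choice of $v_0$, we have $q_\alpha\notin\fm$.

The function $y=t_i(R\,b)=c_i(R\beta)^{e_i}$ is univalent on $\D_4$, since $\cP_i(\lambda_i^{-k_i}y)=\psi$. Set
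$$\xi=[y],\qquad \tau_j=\frac{t_j(R\,b)-y(0)}{y'(0)},\quad j\in I.$$
Then $\tau_i=\xi$ and $|\tau_j-\tau_{j'}|\asymp R^{-\gamma_{jj'}}/|\beta'(0)|$. We have $l=O(\log\log R)$, while $\log|\beta'(0)|$ and $\log|y'(0)|$ are $O(\log R)=o(d^l)$. By the definition of closeness, \eqref{nodes} holds. Further,
$$f_{j,m}\circ b=y'(0)^{-m-2}\,S(Q)^{(m)}\circ\tau_j,$$
and $y'(0)$ is a unit of $\cO$. Therefore
$$h\circ b=\frac{v_0\circ b}{\prod_\alpha q_\alpha}\,h_D$$
for a polynomial $D$ over $\cO$ with a coefficient outside $\fm$. Since $u_{q_\alpha}\equiv 0$ and $v_0\circ b$ has $o(d^l)$ zeros and poles, Proposition \ref{local} gives \eqref{piece}. The principal pieces do not form a negligible family, so $h\not\equiv 0$.

{\it Step 2: all pieces.} Let $\varphi\geq 0$ be a test function on $\C^*$. Choose a compact subset of $\Omega$ whose interior covers the support of $\varphi$ up to $\nu_j$-measure $\eps$ for every $j$. We apply \eqref{glue} to the principal pieces in this set that satisfy \eqref{piece}. The first sum in \eqref{glue} is then $o(R^\rho)$.

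Let $j\in E$. Every $j$-piece has exactly one principal twin $B$ with $j\in I(B)$, possibly itself. On this twin $\cP_j(t_j(R\,b))=A_j^{\circ l}\circ\sigma_j$, with $\sigma_j\to\id$. By \eqref{crit},
$$\langle\Crit\cP_j(t_j(Rw)),\chi_B\rangle\geq(1-\eps)\kappa_j\,d_j^l\,\mu_j(V).$$
Summing over $B$ and comparing with \eqref{crit2}, we find that $\langle\Crit\cP_j(t_j(Rw)),\widetilde\varphi\rangle\leq C\eps R^\rho$. The coefficients from $\cS_\rho$ have $o(R^\rho)$ poles. Hence
\begin{equation}\label{poles}
\langle\dv_\infty h,\widetilde\varphi\rangle\leq C\eps R^\rho
\end{equation}
for large $n$, with $C$ independent of $\eps$. By \eqref{glue}, $\liminf R^{-\rho}\langle\dv h,\varphi\rangle\geq 0$.

By \eqref{nev} and the first main theorem, the functions $R^{-\rho}\log|h(Rw)|$ are bounded in $L^1_{\rm loc}(\C^*)$, and each of their distributional limits is non-positive. We have just shown that such a limit is subharmonic. A subharmonic function on $\C^*$ that is bounded above is constant, so $\langle\dv h,\varphi\rangle=o(R^\rho)$. Returning to \eqref{glue}, we obtain \eqref{poles} for the zeros of $h$ as well. Since $\widetilde\varphi=\varphi$ outside the pieces with index in $E$, and $\eps$ is arbitrary, this completes the induction.
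\end{proof}

\subsection{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{germs}]
The assertion means that the functions $\cP_j\circ t_j$ are differentially independent over $\cS_\rho$. If $\rho_i<\rho_j$, then $\cP_i\circ t_i\in\cS_{\rho_j}$. Adjoining the functions in increasing order of $\rho_j$, we may thus assume that all $\rho_j$ are equal.

Put $i$ and $j$ in one group if $x_i$ and $x_j$ are algebraically dependent over $\C$. Then $s_i\neq s_j$, since otherwise $i$ and $j$ would be linked, with $s=s_i^{\gcd(e_i,e_j)}$. Choose a representative $i$ in each group. For every $j$ in this group, replace $\cP_j\circ t_j=x_j\circ s_j$ by $x_i\circ s_j$. Each of these two functions is algebraic over the other, so differential independence is not affected. We are now in the situation of Proposition \ref{count}, and the $N$ functions $S(\cP_j)\circ t_j$ are differentially independent over $\cS_\rho$. They lie in the differential field generated over $\cS_\rho$ by the $N$ functions $\cP_j\circ t_j$. Hence the latter are differentially independent too.
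\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A linked pair gives a dependence by definition. Conversely, assume that there is a non-trivial relation and that no two indices are linked. Notice that for coprime $e_i,e_j$ the existence of $s$ with $t_i=c_is^{e_i}$, $t_j=c_js^{e_j}$ is equivalent to the identity
\begin{equation}\label{mono}
(t_i/c_i)^{e_j}=(t_j/c_j)^{e_i}.
\end{equation}

We first restrict to a curve. Take a general point of $X$, and a tangent vector on which no $dt_j$ vanishes and $d\log t_i/d\log t_j\notin\mathbb Q$ for every algebraically independent pair $t_i,t_j$. Take an irreducible curve through this point with this tangent. The relation stays non-trivial on the curve, and the $t_j$ stay non-constant. If \eqref{mono} holds on the curve, then $t_i,t_j$ are algebraically dependent on $X$, and so \eqref{mono} holds on $X$. Thus no linked pairs appear, and we may assume that $X$ is a smooth projective curve.

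Choose a relation involving a minimal set of indices, a pole of one of the corresponding $t_j$, and a local parameter $1/z$ at this point. If $t_i$ is finite at the point, all $\cP_i^{(m)}(t_i)$ are meromorphic there, and we regard them as coefficients. By minimality, we obtain a non-trivial relation among the remaining functions, with coefficients meromorphic at $z=\infty$. This contradicts Theorem \ref{germs}.

By the case $N=2$, indices $i\neq j$ are linked exactly when $\cP_i(t_i)$ and $\cP_j(t_j)$ are algebraically dependent over $\C$. This gives the equivalence relation. Differentiating such a dependence with respect to $s$, we see that $\cP_j^{(m)}(t_j)$ is algebraic over $\C(s,\cP_i(t_i),\dots,\cP_i^{(m)}(t_i))$. Hence the functions with $m\leq M$ attached to one index from each class form a transcendence basis.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
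Let $r$ be the number of classes. The projections of $X$, and of its image, to the coordinates of one class have irreducible curves as their Zariski closures. So $X$ and its image each lie in a product of $r$ irreducible curves. By Theorem \ref{main}, the Zariski closure of the image has dimension $r$, and Corollary \ref{cor1} follows. Corollary \ref{cor2} holds because $z+b$ and $z+b'$ satisfy no identity \eqref{mono} when $b\neq b'$.
\end{proof}

Finally, notice that special functions must be excluded from Theorem \ref{main} even when no derivatives are involved. Indeed, $e^z$ is a Poincar\'e function of $z^2$, and the functions $e^z$, $e^{z^2}$, $e^{z+z^2}$ are algebraically dependent although any two of them are independent. Linked pairs, including ones with $e_i\neq e_j$, do occur for non-special functions (see \cite{pak}, Section 3).

\end{document}
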